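\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{times,microtype,amsmath,amsthm,amssymb,xspace}
\usepackage[colorlinks]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOmega}{\widetilde{\Omega}}
\newcommand{\tTheta}{\widetilde{\Theta}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\lfdfs}{\textsc{lf-dfs}\xspace}
\newcommand{\lfmis}{\textsc{lf-mis}\xspace}
\newcommand{\kernel}{\textsc{kernel-dag}\xspace}
\newcommand{\degen}{\textsc{degen}\xspace}
\newcommand{\chase}{\textsc{chase}\xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{Tight Semi-Streaming Pass Lower Bounds for\\ Lexicographic DFS and Dynamic Programming on DAGs}
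\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove tight polynomial lower bounds on the number of passes that semi-streaming algorithms, which have $\tO(n)$ space, need for basic problems on $n$-node graphs. Our main result concerns the textbook depth-first search (DFS), which breaks ties by vertex label. Its forest can trivially be built in $O(n)$ passes, and Ghosh and Janfaza recently showed that $n^{1/2+o(1)}$ passes suffice on DAGs. We show that on general graphs, directed or undirected, every randomized semi-streaming algorithm needs $\tOmega(n)$ passes. More generally, the space complexity with $p\le n/\mathrm{polylog}(n)$ passes is $\tTheta(n^2/p)$. This holds although the problem has communication complexity $O(n\log n)$. The largest pass lower bound previously known for a graph problem with near-linear communication was $\tOmega(n^{1/3})$.

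The same method shows that the $O(\sqrt n)$-pass algorithm for dynamic programs over a topological ordering is optimal up to polylogarithmic factors. It settles the pass complexity of the kernel of a DAG and of the lexicographically-first maximal independent set at $\tTheta(\sqrt n)$. It also raises the lower bound for $k$-cores and degeneracy from $\tOmega(n^{1/3})$ to $\tOmega(\sqrt n)$ passes. All the bounds are unconditional and hold for insert-only streams without repeated edges.
\end{abstract}

\section{Introduction}

A semi-streaming algorithm \cite{FKMSZ05} reads the edges of an $n$-node graph in passes and keeps $\tO(n):=O(n\cdot\mathrm{polylog}(n))$ bits of memory. Many classical graph algorithms handle one vertex at a time, so they can be run in this model with $O(n)$ passes. The basic question of multipass streaming is how far this number can be reduced.

\paragraph{Motivation and Background.}
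There has been rapid progress on the algorithmic side. Ghosh and Janfaza \cite{GJ26} gave $n^{1/2+o(1)}$-pass algorithms for topological sorting and strongly connected components (SCCs). They also showed that a broad class of dynamic programs (DPs) over a known topological ordering can be evaluated in $O(\sqrt n)$ passes. Since DFS is the classical tool for sorting and SCCs, they asked whether their results extend to DFS itself. They obtained $n^{1/2+o(1)}$ passes for the lexicographically-first DFS forest of a DAG. For this forest in general graphs, nothing polynomially better than $O(n)$ passes was known.

The evidence in \cite{GJ26} that $\sqrt n$ passes are necessary rests on conjectured lower bounds for reachability and topological sorting. These conjectures are false: Hoppenworth, Li, Mahabadi, and Tarnawski \cite{HLMT26} solve both problems in $n^{1/3+o(1)}$ passes. So it was open whether there is a real barrier at $\sqrt n$ passes, or at $n$ passes, for any problem of this kind.

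Near-linear pass lower bounds are easy for problems such as triangle detection, which need $\Omega(n^2)$ bits of two-party communication however many rounds are allowed. The problems above can be solved with $\tO(n)$ bits of communication, so a lower bound has to exploit the limit on rounds. Assadi, Chen, and Khanna \cite{ACK19} introduced \emph{hidden pointer chasing} for this purpose. They proved that the lexicographically-first maximal independent set needs $\tOmega(n^{1/5})$ passes. Assadi, Ghosh, Loff, Mittal, and Mukhopadhyay \cite{AGLMM24} sharpened the method and proved that $k$-cores and degeneracy need $\tOmega(n^{1/3})$ passes, although they have $\tO(n)$ communication. To our knowledge, $1/3$ was the largest exponent known for any such graph problem, and none of these polynomial bounds was matched by an algorithm.

\paragraph{Our Contributions with Comparison to Prior Work.}
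We show that both barriers are real. First, lexicographically-first DFS needs $\tOmega(n)$ passes. The trivial algorithm is therefore essentially optimal, and the DAG promise in \cite{GJ26} cannot be removed. Reif \cite{Reif85} proved that this problem is P-complete, which is conditional evidence that it is inherently sequential. Our theorem is an unconditional and tight streaming counterpart of his result.

Second, a DP with one bit per vertex already needs $\tOmega(\sqrt n)$ passes, even if the topological ordering is given for free. Thus the generic DP theorem of \cite{GJ26} is optimal. The same bound closes the gap left in \cite{ACK19} for maximal independent sets, and it extends to degeneracy, where it improves on \cite{AGLMM24}.

We do not obtain a new bound for reachability itself. Our results do show that it is polynomially easier than each of the problems studied here.

\subsection{Our Results}

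The problems are defined in Section~\ref{sec:problems}. Our main result is the following.

\begin{theorem}\label{thm:dfs}
There is a constant $c$ such that, for all large $n$ and all $p\le n/\log^c n$, every randomized $p$-pass algorithm for \lfdfs uses at least $n^2/(p\log^c n)$ bits of space. This holds for undirected graphs and for digraphs, even if the task is only to decide which of two given vertices is discovered first.
\end{theorem}

A simple algorithm uses $O((n^2/p)\log n)$ space (Proposition~\ref{prop:upper}), so the whole tradeoff is tight.

\begin{corollary}\label{cor:dfs}
The semi-streaming pass complexity of \lfdfs is $\tTheta(n)$.
\end{corollary}

Our next theorem gives the square-root barrier.

\begin{theorem}\label{thm:sqrt}
For $p\le n/\log^6 n$, every randomized $p$-pass algorithm for any of the following problems uses $\Omega\big(n^2/(p^2\log^4 n)\big)$ bits of space:
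\begin{itemize}
\item \kernel, even if a topological ordering is known in advance;
\item \lfmis;
\item \degen.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:sqrt}
The semi-streaming pass complexity of \kernel and of \lfmis is $\tTheta(\sqrt n)$. That of \degen is $\tOmega(\sqrt n)$.
\end{corollary}

\subsection{Other Related Work}

If ties may be broken arbitrarily, a DFS tree of an undirected graph can be found in $\tO(\sqrt n)$ semi-streaming passes \cite{CFHT20}, improving on \cite{KM19}. Single-pass DFS is studied in \cite{CTY26}. For reachability, Guruswami and Onak \cite{GO13} proved a lower bound of $\Omega(\log n/\log\log n)$ passes.

Our communication bound belongs to the study of pointer chasing \cite{NW93} and uses tools from query-to-communication lifting. Blockwise density and its use with the inner product come from \cite{GLMWZ16}, and the density-restoring partition comes from \cite{GPW20}. Lifting with the inner product for randomized protocols is due to \cite{CFKMP21}. Lemma~\ref{lem:simulate} is a simple average-case, round-preserving statement of that type, which we prove in full. Related tools were applied to ordinary pointer chasing in \cite{MYZ25}. Our local graph gadgets are in the spirit of the P-completeness proofs in \cite{Reif85,AM87,Cook85,AM84}.

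\subsection{Technical Overview}

\paragraph{Table Chasing.}
We use a computation with $T$ stages, each of which reads a few entries from its own tables of $N$ entries. The entries read in one stage determine the addresses for the next. Each entry is an inner product of a $B$-bit string held by Alice and one held by Bob. We show that a protocol with $T/2$ messages needs $\Omega(TNB)$ bits, which is nearly the length of the entire input.

Following a single pointer would not give this bound, because the players could follow sampled pointers from many stages in parallel and use the resulting paths as shortcuts, as in \cite{UY91}. We therefore let the state consist of $\Theta(\log T)$ addresses and update it by Feistel rounds, which are bijections. A random state stays random through stages that the players have learned completely. At any stage that they have mostly not learned, it is very likely to read unknown entries and be randomized afresh.

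\paragraph{DFS.}
For a near-linear bound, both $T$ and $N$ must be $n/\mathrm{polylog}(n)$. We can afford only polylogarithmically many vertices per table, although a table has almost $n$ entries. The key observation is that all tables can share their \emph{row} vertices. The $\tau$th bit lookup gets just two \emph{column} vertices, and each row is joined to one of the two according to its bit. Columns are labeled in order of $\tau$. By the time of lookup $\tau$, all earlier columns have been discovered. So when the search enters a row, its smallest undiscovered neighbor encodes the correct bit of the current table.

It remains to steer the search to the correct row while using up only polylogarithmically many vertices. We show that DFS can run any program in which no instruction is executed twice. We then write such a program that carries the address through a butterfly network. The addresses are random, so a few copies of each network node serve the whole run.

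\paragraph{Dynamic Programming and Degeneracy.}
Here each table gets its own rows. We take $N$ and $B$ to be about $n/p$ and $T$ to be about $p$. This gives a monotone circuit with $O(n)$ gates that hides about $n^2/p$ bits. Kernels evaluate such circuits directly. For degeneracy, we design the circuit so that its values do not change when signals are also allowed to travel backwards along wires.

\subsection{Organization}

Section~\ref{sec:prelims} contains definitions and standard facts. Section~\ref{sec:chase} proves the communication lower bound. Sections~\ref{sec:dfs} and~\ref{sec:sqrt} prove Theorems~\ref{thm:dfs} and~\ref{thm:sqrt}, and can be read independently of each other. Section~\ref{sec:classes} records the resulting separations.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation, Terminology, and Model}

\paragraph{Notation and terminology.}
Logarithms are in base $2$, and $[k]:=\{1,\ldots,k\}$. A tilde hides polylogarithmic factors. For a vector $z$ and a set $J$ of coordinates, $z_J$ is the restriction of $z$ to $J$. The \emph{distance} between two distributions is their total variation distance. Graphs are simple, and their vertex set is $[n]$ with its natural order.

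\paragraph{The streaming model.}
Each edge appears exactly once in the stream. The order is adversarial and is the same in every pass. An algorithm must be correct with probability at least $2/3$ on every input. Its running time is not restricted.

\paragraph{The communication model.}
Alice and Bob alternately send messages, and the receiver of the last message announces the answer. Given the earlier messages, the possible next messages form a prefix-free set. The cost of a protocol is the largest possible total length of its messages. In a graph problem, the edges are partitioned between the players.

\subsection{Problems}\label{sec:problems}

\begin{description}
\item[\lfdfs] (Lexicographically-First DFS Forest): Output the forest of the following search. From the current vertex, move to its smallest undiscovered (out-)neighbor, and backtrack if there is none. Start each new tree at the smallest undiscovered vertex. Since roots, and children of the same vertex, are discovered in increasing order, the forest determines the order of discovery.
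\item[\kernel] (Kernel of a DAG): A DAG has a unique vertex set $I$ such that $v\in I$ if and only if no in-neighbor of $v$ is in $I$. Decide whether a given vertex is in $I$. With the edges reversed, $I$ is the set of losing positions of the game in which two players alternately move a token along an edge.
\item[\lfmis] (Lexicographically-First Maximal Independent Set): Scan the vertices of an undirected graph in order, and select a vertex if none of its neighbors has been selected. Decide whether a given vertex is selected.
\item[\degen] (Degeneracy): Given $k$, decide whether an undirected graph has a nonempty subgraph of minimum degree at least $k$. Equivalently, decide whether its $k$-core is nonempty, or whether its degeneracy is at least $k$.
\end{description}

\subsection{Basic Tools and Facts}

The first fact follows by passing the memory contents back and forth.

\begin{fact}\label{fact:stream}
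A $p$-pass algorithm with $S$ bits of space gives a protocol for the same problem with $2p-1$ messages of $S$ bits each.
\end{fact}

The next fact follows from Fourier inversion.

\begin{fact}\label{fact:xor}
The distance from uniform of a random variable $Z$ on a finite abelian group is at most $\frac12\sum_{\chi}|\EE\,\chi(Z)|$, where the sum is over the nontrivial characters.
\end{fact}

The last fact follows by coupling two sequences one term at a time.

\begin{fact}\label{fact:hybrid}
Let $P$ and $Q$ be distributions on sequences of length $\ell$. Let $\delta_i$ be the expected distance between their conditional laws for the $i$th term, given a prefix drawn from $P$. Then the distance between $P$ and $Q$ is at most $\sum_{i=1}^\ell\delta_i$.
\end{fact}

\section{A Communication Lower Bound for Table Chasing}\label{sec:chase}

Fix integers $T\ge2$, $\nu\ge1$, and $b\ge20$, and put
\[
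N:=2^\nu,\qquad K:=\lceil\log T\rceil+7,\qquad \sigma:=K\nu,\qquad B:=b\sigma .
\]
Let $\FF$ be the field with $2^\sigma$ elements, represented by $\sigma$-bit strings in a polynomial basis. We split each $w\in\FF$ into $K$ \emph{addresses} $w[1],\ldots,w[K]\in\{0,1\}^\nu$.

There is one \emph{table} for each $(h,j)\in[2T]\times[K]$. It consists of the $N$ \emph{cells} $(h,j,a)$ with $a\in\{0,1\}^\nu$. Let $\cC$ be the set of all cells and let $m:=|\cC|=2TKN$. Each of $2T$, $K$, and $N$ is at most $2^\sigma$, so
\begin{equation}\label{eq:params}
m\le2^{3\sigma}\qquad\text{and}\qquad 2^{-\sigma}\le2^{-K}\le\frac1{128T}.
\end{equation}
Given $z\in\FF^\cC$, set $w_0=w_1=0$ and
\begin{equation}\label{eq:rec}
w_{h+1}:=w_{h-1}+\sum_{j=1}^K z_{(h,j,w_h[j])}\qquad(h=1,\ldots,2T).
\end{equation}
The \emph{value} of $z$ is the first bit of $w_{2T+1}$. \emph{Stage} $t\in[T]$ consists of the tables with $h\in\{2t-1,2t\}$. The \emph{state} after stage $t$ is $s_t:=(w_{2t},w_{2t+1})$. For any fixed contents of stage $t$, the map $s_{t-1}\mapsto s_t$ is a bijection, since \eqref{eq:rec} can be solved for $w_{h-1}$.

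In the problem $\chase(T,N,b)$, Alice has $x_c\in\FF^b$ and Bob has $y_c\in\FF^b$ for every cell $c$. They must find the value of $z$, where $z_c:=\langle x_c,y_c\rangle$ is the inner product over $\FF$.

\begin{theorem}\label{thm:chase}
Suppose that a randomized protocol for $\chase(T,N,b)$ has at most $T/2$ messages and is correct with probability at least $0.65$ on uniformly random inputs. Then its cost is at least $TNB/256$.
\end{theorem}

We first prove a lower bound for algorithms that query $z$ directly, and then transfer it to protocols.

\subsection{Query Algorithms}

An \emph{$r$-round query algorithm} chooses sets $\emptyset=D_0\subseteq D_1\subseteq\cdots\subseteq D_r\subseteq\cC$. It chooses $D_i$ after seeing $z_{D_{i-1}}$, and it answers after seeing $z_{D_r}$. It may use random coins.

\begin{lemma}\label{lem:query}
Let $r\le T/2$ and let $z$ be uniform. For every $r$-round query algorithm, the probability that it finds the value of $z$ and has $|D_r|\le TN/4$ is at most $1/2+1/128$.
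\end{lemma}

\begin{proof}
We may fix the coins. Put $t_0:=1$. For $i\ge1$, let $t_i$ be the first stage after $t_{i-1}$ that contains at most $N/2$ cells of $D_i$, and put $t_i:=\infty$ if there is none. Let $E_i$ consist of $D_i$ and all cells in stages before $t_i$. These sets are nested and $E_0=\emptyset$. Let $H_i$ be the history $(z_{E_0},\ldots,z_{E_i})$. Then $H_{i-1}$ determines $D_i$, $t_i$, and $E_i$. Hence, given $H_i$, the cells outside $E_i$ are independent and uniform.

If $t_i<\infty$, let $\delta_i$ be the distance from uniform of $s_{t_i}$ given $H_i$. Otherwise put $\delta_i:=0$. Given $H_i$, the state $s_{t_i}$ is independent of the later stages, and these stages act by bijections. Therefore
\begin{equation}\label{eq:later}
\text{given $H_i$, every $s_t$ with $t_i\le t\le T$ is within distance $\delta_i$ of uniform.}
\end{equation}

We have $\delta_0=0$, since $w_2$ and $w_3$ are independent and uniform. We claim that $\EE\delta_i\le\EE\delta_{i-1}+2^{1-K}$. Fix $H_{i-1}$ such that $t:=t_i$ is finite. Call $w\in\FF$ \emph{blocked at $h$} if all $K$ cells $(h,j,w[j])$ lie in $D_i$. Each table of stage $t$ has at most half of its cells in $D_i$. So for $h\in\{2t-1,2t\}$, at most a $2^{-K}$ fraction of $\FF$ is blocked at $h$. The word $w_{2t-1}$ is part of $s_{t-1}$, and $t-1\ge t_{i-1}$. By \eqref{eq:later}, it is blocked at $2t-1$ with probability at most $2^{-K}+\delta_{i-1}$.

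Now fix $H_i$, which determines $s_{t-1}$, and suppose that $w_{2t-1}$ is not blocked. The sum defining $w_{2t}$ then contains a cell outside $E_i$. So $w_{2t}$ is uniform, and it is independent of the tables with $h=2t$. Likewise, given any value of $w_{2t}$ that is not blocked at $2t$, the word $w_{2t+1}$ is uniform. Thus $\delta_i\le2^{-K}$ in this case. In the other case $\delta_i\le1$, and the claim follows.

We conclude that $\EE\delta_r\le r2^{1-K}\le1/128$. The answer is determined by $H_r$. By \eqref{eq:later} with $t=T$, the probability that it is correct and $t_r<\infty$ is at most $1/2+1/128$.

Finally, suppose that $t_r=\infty$. At most $r$ stages were chosen as some $t_i$, and every other stage contains more than $N/2$ cells of $D_r$. Hence $|D_r|>(T-r)N/2\ge TN/4$.
\end{proof}

\subsection{From Protocols to Query Algorithms}

A nonempty set $X\subseteq(\FF^b)^\cC$ is \emph{dense on} $U\subseteq\cC$ if a uniform $x\in X$ satisfies $\Pr[x_J=\alpha]\le2^{-3B|J|/4}$ for all $J\subseteq U$ and all $\alpha$. The next two lemmas are versions of standard tools from \cite{GLMWZ16} and \cite{GPW20}, respectively.

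\begin{lemma}\label{lem:extract}
Let $X$ and $Y$ be dense on $U$, and let $(x,y)$ be uniform in $X\times Y$. The distance from uniform of $z_U$ given $x$ is at most $2^{-\sigma}$ in expectation over $x$. The same holds with $y$ in place of $x$.
\end{lemma}

\begin{proof}
The characters of $\FF^U$ are $\chi_\alpha(z)=(-1)^{\mathrm{Tr}(\sum_c\alpha_cz_c)}$ for $\alpha\in\FF^U$, where $\mathrm{Tr}$ is the trace to $\FF_2$. Let $\alpha\ne0$ have support $J$. The exponent is a nondegenerate $\FF_2$-bilinear form in $x_J$ and $y_J$. So the matrix $A[x_J,y_J]:=\chi_\alpha(z)$ has orthogonal rows and spectral norm $2^{B|J|/2}$. Let $\pi$ and $\rho$ be the probability vectors of $x_J$ and $y_J$. By density, each has Euclidean norm at most $2^{-3B|J|/8}$. Hence
\[
\EE_x\big|\EE_y\,\chi_\alpha(z)\big|\le\|\pi\|_2\,\|A\rho\|_2\le2^{-B|J|/4}.
\]
At most $2^{\sigma|J|}$ vectors $\alpha$ have support $J$, and $B\ge20\sigma$. By \eqref{eq:params}, the sum over all $\alpha\neq0$ is at most $(1+2^{-4\sigma})^m-1\le2\cdot2^{-\sigma}$. Now apply Fact~\ref{fact:xor}. The statement for $y$ is symmetric.
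\end{proof}

\begin{lemma}\label{lem:partition}
Let $U\subseteq\cC$. Every nonempty $X\subseteq(\FF^b)^\cC$ can be partitioned into parts $P$, each with a set $I_P\subseteq U$, such that $x_{I_P}$ is constant on $P$ and $P$ is dense on $U\setminus I_P$. Moreover, the part $P$ containing a uniform element of $X$ satisfies
\[
\EE\log(|X|/|P|)\le\tfrac34B\,\EE|I_P|+2 .
\]
\end{lemma}

\begin{proof}
We remove parts one at a time. Let $R$ be the remaining set. Choose an inclusion-maximal $I\subseteq U$ for which some value $\alpha$ is taken by $x_I$ on at least a $2^{-3B|I|/4}$ fraction of $R$. The empty set qualifies, so such an $I$ exists. Remove the part $P:=\{x\in R:x_I=\alpha\}$ and put $I_P:=I$. A set $J$ violating the density of $P$ on $U\setminus I$ would make $I\cup J$ qualify, contradicting maximality.

We have $\log(|X|/|P|)\le\frac34B|I|+\log(|X|/|R|)$. Number the elements of $X$ in reverse order of removal. When element $k$ is removed, $|R|\ge k$. So the average of the last term is at most $\frac1{|X|}\sum_{k\le|X|}\log(|X|/k)\le\log e<2$.
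\end{proof}

\begin{lemma}\label{lem:simulate}
Consider a deterministic protocol with $r$ messages and cost $C$, run on uniform inputs. One can define sets $D_1\subseteq\cdots\subseteq D_r$ as functions of the inputs so that:
\begin{enumerate}
\item $\EE|D_r|\le4(C+2r)/B$;
\item the joint distribution of $D_r$, the answer, and $z$ is within distance $(r+1)2^{-\sigma}$ of the corresponding distribution for some $r$-round query algorithm on a uniform $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We let the players send extra information. After $i$ extended messages, the inputs are uniform in a rectangle $X\times Y$, and the extended transcript determines a set $D_i$. Starting from $D_0=\emptyset$, we maintain two properties:
\begin{itemize}
\item[(a)] both $X$ and $Y$ are dense on $\cC\setminus D_i$;
\item[(b)] the extended transcript determines the input on $D_i$ of the player who sent message $i$.
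\end{itemize}
Suppose that Alice sends message $i$; the case of Bob is symmetric. She sends her original message and then $x_{D_{i-1}}$. She then applies Lemma~\ref{lem:partition}, with $U=\cC\setminus D_{i-1}$, to the set of her inputs that are still possible, and announces the part $P$ containing $x$. Put $D_i:=D_{i-1}\cup I_P$. Bob's set has not changed, so (a) and (b) hold.

\emph{The number of queries.} Let $F_A$ be the set $D_i$ reached after Alice's latest message, initially empty, and define $F_B$ in the same way for Bob. Put
\[
\Phi:=\big(B(m-|F_A|)-\log|X|\big)+\big(B(m-|F_B|)-\log|Y|\big).
\]
Initially $\Phi=0$, and by (b) we always have $\Phi\ge0$. Consider an extended message of Alice. Whenever she announces a function of her input, the expected drop in $\log|X|$ is the conditional entropy of the announcement. For the original message, this is at most its expected length. For $x_{D_{i-1}}$, it is at most $B|D_{i-1}\setminus F_A|$. For the part, it is at most $\frac34B\,\EE|I_P|+2$. Meanwhile $|F_A|$ grows by $|D_{i-1}\setminus F_A|+|I_P|$. Summing over all messages gives $0\le C+2r-\frac B4\EE|D_r|$, which is the first statement.

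\emph{The query algorithm.} Consider the random sequence
\[
D_1,\ z_{D_1},\ D_2,\ z_{D_2\setminus D_1},\ \ldots,\ D_r,\ z_{D_r\setminus D_{r-1}},\ \text{answer},\ z_{\cC\setminus D_r}.
\]
For $0\le i\le r$, let $V_i$ consist of the first $i$ extended messages and the whole input of the player who acts next. Then $V_i$ determines $D_{i+1}$, or the answer if $i=r$. By (b), it also determines $z_{D_i}$. So it determines everything in the sequence before the $(i+1)$st block of $z$. By (a) and Lemma~\ref{lem:extract}, that block is within expected distance $2^{-\sigma}$ of uniform given $V_i$. By convexity, the same is true given only the preceding terms of the sequence.

The query algorithm draws each set $D_i$, and finally its answer, from the conditional law of that term given the preceding terms. If these terms have probability zero, it makes no further queries and answers $0$. On a uniform $z$, each block that it sees is exactly uniform. The two sequences thus have the same conditional laws except at the $r+1$ blocks of $z$. Fact~\ref{fact:hybrid} gives the second statement.
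\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chase}]
Fix the coins so that the success probability is still at least $0.65$. Let the protocol have $r\le T/2$ messages and cost $C$. By \eqref{eq:params}, $(r+1)2^{-\sigma}\le1/128$. Lemmas~\ref{lem:query} and~\ref{lem:simulate} give
\[
0.65\le\tfrac12+\tfrac1{128}+\tfrac1{128}+\Pr\big[|D_r|>TN/4\big].
\]
The last probability therefore exceeds $1/8$, so $\EE|D_r|\ge TN/32$ and $C+2r\ge TNB/128$. Since $N\ge2$ and $B\ge160$, we have $2r\le T\le TNB/256$. The theorem follows.
\end{proof}

\section{Lower Bound for Lexicographically-First DFS}\label{sec:dfs}

In this section, we prove Theorem~\ref{thm:dfs}. We first show that DFS can execute a certain kind of program. We then solve \chase with such a program of size $\tO(N)$.

\subsection{Running a Program with DFS}

A \emph{program} has Boolean variables, all initially $0$, and a finite set of instructions, one of which is the start. It also has an integer $\Lambda$ and a designated instruction $\ret(\tau,\beta)$ for each $\tau\in[\Lambda]$ and $\beta\in\{0,1\}$. The instructions are of the following types.
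\begin{itemize}
\item A \emph{jump} goes to a specified instruction.
\item A \emph{setter} sets a variable to $1$ and goes to a specified instruction.
\item A \emph{tester} reads a variable and goes to one of two specified instructions according to its value.
\item A \emph{fetch} $u$, when it is the $\tau$th fetch executed in the run, goes to $\ret(\tau,M[u,\tau])$.
\item The two instructions $\mathrm{halt}_0$ and $\mathrm{halt}_1$ end the run with output $0$ and $1$.
\end{itemize}
The input of the program is the Boolean matrix $M$, which has one row for each fetch instruction and $\Lambda$ columns. A run is \emph{legal} if it halts, executes at most $\Lambda$ fetches, and executes no instruction twice.

\begin{lemma}\label{lem:compile}
Suppose that a program has $L$ instructions and that each variable is mentioned by at most $\mu\ge1$ of them. For each input $M$, there is an undirected graph $G_M$ with the following properties.
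\begin{enumerate}
\item Its ordered vertex set does not depend on $M$, has size $O(L\mu+\Lambda)$, and contains two fixed vertices $f_0,f_1$.
\item Its edges are a fixed set, together with one edge for each pair $(u,\tau)$, determined by $M[u,\tau]$.
\item If the run on $M$ is legal and has output $\beta$, then the lexicographically-first DFS discovers $f_\beta$ before $f_{1-\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction has three steps.

\emph{Step 1: Removing the variables.} We introduce instructions called \emph{probes}, which come in pairs $\{u,\bar u\}$. A probe $u$ goes to $\nxt_1(u)$ if its partner $\bar u$ has already been executed, and to $\nxt_0(u)$ otherwise.

For each setter and each tester of the same variable, create a pair of probes and give one to each. Replace a setter by a jump followed by a chain of all its probes, which is traversed to the end whatever the outcomes. Replace a tester by a jump followed by a chain of its probes. As soon as one of these finds its partner executed, control goes to the tester's successor for value $1$. If none does, control goes to the successor for value $0$. A variable equals $1$ exactly when one of its setters has been executed. So a legal run stays legal and has the same output. There are at most $L\mu$ probes. We also add a new jump as the start instruction.

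\emph{Step 2: A greedy walk.} Create a vertex $e_u$ for each instruction $u$, a vertex $g_u$ for each probe $u$, and \emph{column} vertices $c_{\tau,0},c_{\tau,1}$ for each $\tau\in[\Lambda]$. Call these the \emph{main} vertices, and put $f_\beta:=e_{\mathrm{halt}_\beta}$. Give them the following ordered lists of out-neighbors:
\[
\begin{array}{lll}
e_u: & (e_{u'}) & \text{for a jump $u$ with target $u'$},\\[2pt]
e_u: & (g_u,\ e_{\nxt_1(u)}) & \text{for a probe $u$},\\[2pt]
g_u: & (g_{\bar u},\ e_{\nxt_0(\bar u)}) & \text{for a probe $u$},\\[2pt]
e_u: & (c_{1,M[u,1]},\ \ldots,\ c_{\Lambda,M[u,\Lambda]}) & \text{for a fetch $u$},\\[2pt]
c_{\tau,\beta}: & (c_{\tau,1-\beta},\ e_{\ret(\tau,1-\beta)}). &
\end{array}
\]
The \emph{greedy walk} begins at the vertex of the start instruction and always moves to the first unvisited vertex in the current list.

We claim that the walk follows a legal run, with this invariant. Just before it enters $e_u$, the visited vertices are the $e$-vertices of the instructions already executed, both $g$-vertices of each pair with an executed probe, and both columns of each completed fetch. By legality, the $e$-vertex of the next instruction is always unvisited. This settles jumps. There are three other cases.
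\begin{itemize}
\item If $u$ is a probe and $\bar u$ has been executed, then $g_u$ is visited. The walk moves to $e_{\nxt_1(u)}$.
\item If $u$ is a probe and $\bar u$ has not been executed, the walk is $e_u,\ g_u,\ g_{\bar u},\ e_{\nxt_0(u)}$.
\item If $u$ is the $\tau$th fetch, exactly the columns with index below $\tau$ are visited. With $\beta=M[u,\tau]$, the walk is $e_u,\ c_{\tau,\beta},\ c_{\tau,1-\beta},\ e_{\ret(\tau,\beta)}$.
\end{itemize}
Each case preserves the invariant. In particular, the walk does not get stuck before it reaches the correct halting vertex.

\emph{Step 3: An undirected graph with one vertex order.} Turn each arc from a fetch vertex to a column into an undirected edge. These are the only edges that depend on $M$. Replace every other arc $\alpha=(v,v')$ by a path $v,\alpha^{\rm out},\alpha^{\rm in},v'$ with two new vertices. Order the vertices in the following groups:
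\begin{enumerate}
\item the start vertex;
\item the vertices $\alpha^{\rm out}$ of arcs that are first in their list;
\item the vertices $\alpha^{\rm out}$ of arcs that are second in their list;
\item the columns, by increasing $\tau$;
\item all remaining vertices.
\end{enumerate}
This defines $G_M$, and the first two properties hold.

We show by induction that, until the run halts, DFS discovers the main vertices in the order of the greedy walk and enters each subdivided arc only from its tail. Suppose that it has just discovered a main vertex $v$.

If $v$ is a fetch vertex, its neighbors are the columns in its list and some vertices $\alpha^{\rm in}$. The columns come first and are in list order, so DFS makes the same move as the walk.

Otherwise, the smallest neighbors of $v$ are the vertices $\alpha^{\rm out}$ of its own arcs, in list order. By induction, the interior vertices of these arcs are undiscovered. DFS follows the first arc through $\alpha^{\rm out}$ and $\alpha^{\rm in}$. If the head is undiscovered, DFS discovers it. If not, DFS backtracks to $v$ and follows the second arc. Since the walk is not stuck, one of the heads is undiscovered, and the first such head is the next vertex of the walk. This completes the induction and proves the third property.
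\end{proof}

\subsection{A Program for Table Chasing}

Let $\nu$ be large, and take $N=2^\nu$, $T=\lfloor N/(4\nu)\rfloor$, and $b=20$. Then $K\le2\nu$ and $B=O(\nu^2)$. There are $2TK\le N$ tables, so we can give them distinct \emph{names} in $\{0,1\}^\nu$. The program has two parts.

\paragraph{The main routine.}
This routine evaluates \eqref{eq:rec} for $h=1,\ldots,2T$, with separate instructions and fresh variables for each $h$. The words $w_0$ and $w_1$ are held in variables that are never set. For each table $(h,j)$, the routine makes $2B$ \emph{requests}, one for each bit of $x_c$ and $y_c$ at the cell $c=(h,j,w_h[j])$. After the requests for all $j\in[K]$, it computes $w_{h+1}$ by evaluating a fixed Boolean circuit of size $\nu^{O(1)}$. This takes one fresh variable and $O(1)$ instructions per gate. At the end, it tests the first bit of $w_{2T+1}$ and halts with that output.

There are $\Lambda:=4TKB$ requests. The table, the player, and the bit position of the $\tau$th request are fixed in advance. Only its address depends on the input. The instruction $\ret(\tau,1)$ sets the variable that stores the requested bit and resumes the routine. The instruction $\ret(\tau,0)$ just resumes it.

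\paragraph{The router.}
We use bit-fixing routing in a butterfly network, as in \cite{VB81}. The \emph{nodes} are the pairs $(d,v)$ with $0\le d\le\nu$ and $v\in\{0,1\}^\nu$. Each node has $\Gamma:=2B(K+\nu)$ \emph{copies}. Each copy has its own code, a variable \emph{busy}, and $\nu$ address variables.

Given $\nu$ variables that hold an address, the macro $\textsc{Call}(d,v)$ tests the busy variables of the copies of $(d,v)$ in order. At the first copy that is not busy, it sets busy, writes the address into that copy's variables, and jumps to that copy's code. If all copies are busy, it jumps to $\mathrm{halt}_0$, and we say that the run \emph{overflows}. Every occurrence of the macro is written out separately, without loops, using $O(\Gamma\nu)$ instructions.

A request to the table named $q$ executes $\textsc{Call}(0,q)$. For $d<\nu$, the code of a copy of $(d,v)$ tests bit $d+1$ of its stored address. It then executes $\textsc{Call}(d+1,v')$ on that address, where $v'$ is $v$ with bit $d+1$ replaced by the tested bit. The code of a copy of $(\nu,v)$ is a single fetch $u$. For this $u$, we define $M[u,\tau]$ to be the input bit that request $\tau$ would ask for if its address were $v$. Each entry of $M$ is thus a fixed bit of $x$ or of $y$.

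\subsection{Correctness and Complexity Analysis}

\begin{lemma}\label{lem:size}
The program has $N\nu^{O(1)}$ instructions, and each variable is mentioned by $\nu^{O(1)}$ of them.
\end{lemma}

\begin{proof}
There are $(\nu+1)N\Gamma$ copies, each containing at most two macros, and $\Gamma=\nu^{O(1)}$. The main routine has $\nu^{O(1)}$ instructions for each $h$, and each of its variables is mentioned for at most three values of $h$. A variable of a copy is mentioned only in the code of that copy and in the macros that call its node. A node with $d=0$ is called by at most $2B$ macros. Any other node has two predecessor nodes, so it is called by $2\Gamma$ macros.
\end{proof}

\begin{lemma}\label{lem:legal}
On uniform inputs $(x,y)$, with probability $1-o(1)$ as $\nu\to\infty$, the run is legal and outputs the value of $z$.
\end{lemma}

\begin{proof}
Suppose first that the run does not overflow. A request with address $a$ to the table named $q$ passes through the nodes
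\begin{equation}\label{eq:route}
(d,\ a_1\cdots a_d\,q_{d+1}\cdots q_\nu),\qquad d=0,\ldots,\nu.
\end{equation}
It ends with one fetch, at the node $(\nu,a)$. So the $\tau$th fetch serves the $\tau$th request and returns the correct bit, and the output is correct. The main routine only moves forward. The code of a copy is entered only when its busy variable has just changed from $0$ to $1$, hence at most once. So the run is legal.

It remains to bound the probability of an overflow. Associate with each table $(h,j)$ the route \eqref{eq:route} for the address $w_h[j]$ defined by \eqref{eq:rec}. Each table receives $2B$ requests, so there is no overflow if every node lies on the routes of at most $K+\nu$ tables.

Assume for now that $z$ is uniform. By \eqref{eq:rec}, the words $w_2,\ldots,w_{2T}$ are independent and uniform. So the addresses of all tables with $h\ge2$ are independent and uniform. Fix a node $(d,v)$. At most $2^d$ names agree with $v$ in the last $\nu-d$ bits. Each corresponding table with $h\ge2$ uses the node with probability $2^{-d}$. The probability that at least $\nu$ of them use it is at most $\binom{2^d}{\nu}2^{-d\nu}\le1/\nu!$. Only $K$ tables have $h=1$. By a union bound over the nodes, the overflow probability is at most $(\nu+1)2^\nu/\nu!=o(1)$.

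For uniform $(x,y)$, Lemma~\ref{lem:extract} with $U=\cC$ shows that $z$ is within distance $2^{-\sigma}=o(1)$ of uniform. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dfs}]
By Lemmas~\ref{lem:compile} and~\ref{lem:size}, the graph $G_M$ has at most $N\nu^{c_0}$ vertices for some constant $c_0$. Given $n$, take the largest $\nu$ with $2^\nu\nu^{c_0}\le n$, and add isolated vertices at the end of the order to reach $n$ vertices. Then both $N$ and $T$ are at least $n/\log^{O(1)}n$.

Give Alice the fixed edges and the edges determined by bits of $x$. Give Bob the edges determined by bits of $y$. No edge occurs twice. Consider a $p$-pass algorithm with space $S$ that decides whether $f_0$ or $f_1$ is discovered first, where $p\le T/4$. By Fact~\ref{fact:stream} and Lemmas~\ref{lem:compile} and~\ref{lem:legal}, it gives a protocol for $\chase(T,N,20)$ with fewer than $T/2$ messages and cost at most $2pS$. On uniform inputs, the protocol succeeds with probability at least $2/3-o(1)\ge0.65$. Theorem~\ref{thm:chase} yields
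\[
2pS\ge TNB/256\ge n^2/\log^{O(1)}n .
\]
This proves the theorem for undirected graphs. Replacing each edge by two opposite arcs does not change the search, which proves it for digraphs.
\end{proof}

For completeness, we record the elementary matching upper bound. Together with Theorem~\ref{thm:dfs}, it gives Corollary~\ref{cor:dfs}.

\begin{proposition}\label{prop:upper}
For $p\le n$, \lfdfs has a deterministic $p$-pass algorithm with $O((n^2/p)\log n)$ bits of space. It also has a protocol with $O(n)$ messages and cost $O(n\log n)$.
\end{proposition}

\begin{proof}
Let $k=\lceil n/p\rceil$. In each pass, store the $k$ smallest undiscovered out-neighbors of every vertex, or all of them if there are fewer. Then continue the search in memory. It has to stop only at a vertex whose $k$ stored neighbors have all been discovered since the pass. So each pass either completes the forest or adds at least $k$ vertices.

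In the protocol, at each of the at most $2n$ steps of the search, both players announce their smallest undiscovered out-neighbor of the current vertex.
\end{proof}

\section{Lower Bounds for Dynamic Programming on DAGs and Degeneracy}\label{sec:sqrt}

In this section, we prove Theorem~\ref{thm:sqrt}. All the reductions start from the same circuit.

\subsection{A Monotone Circuit for Table Chasing}

We use AND and OR gates of unbounded fan-in. The \emph{threshold} $\theta(v)$ of a gate $v$ is its fan-in if $v$ is an AND gate, and $1$ if $v$ is an OR gate. A gate is true when at least $\theta(v)$ of its inputs are true. In particular, gates without inputs provide the two constants. The \emph{neighbors} of a gate are its inputs and the gates that it feeds.

\begin{lemma}\label{lem:circuit}
For each input of $\chase(T,N,b)$, there is a circuit with $O(TK(N+b\sigma^2))$ gates whose output gate equals the value of $z$, such that:
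\begin{enumerate}
\item The gates, their types, and a topological ordering do not depend on the input.
\item The only wires that depend on the input enter certain OR gates, called columns. All wires into a given column are known to one player. Every other gate has a fixed number of neighbors.
\item Every false gate $v$ has fewer than $\theta(v)$ true neighbors.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent each bit by two gates, called its \emph{rails}, where rail $\beta$ is true exactly when the bit equals $\beta$. For each table, given the $2\nu$ rails of its address, we add three layers.
\begin{itemize}
\item Each rail feeds $2B+1$ \emph{duplicates}, which are AND gates with one input.
\item For each $a\in\{0,1\}^\nu$, the \emph{row} $a$ is the AND of all duplicates of the $\nu$ rails that spell $a$. Only the row of the actual address is true.
\item For each of the $2B$ bit positions of a pair $(x_c,y_c)$ and each $\beta\in\{0,1\}$, there is a \emph{column}. It is the OR of the rows whose cell has bit $\beta$ in that position.
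\end{itemize}
The columns are the rails of the addressed pair $(x_c,y_c)$. Each row feeds exactly $2B$ columns.

The inner products and sums in \eqref{eq:rec} take $O(b\sigma^2)$ Boolean operations per table. We carry them out on rails, using AND and OR gates with at most two distinct inputs. Negation just swaps two rails. We then replace each wire from a gate $u$ into an OR gate of this arithmetic part by three gates. Two are one-input AND gates fed by $u$. The third, called a \emph{buffer}, is the AND of these two, and it feeds the OR gate. No value changes. Since $\nu B\le b\sigma^2$, the size bound and the first two properties hold.

For the third property, let $v$ be false. Fewer than $\theta(v)$ of its inputs are true, and every AND gate that it feeds is false. So we only need to check the gates that feed OR gates, namely buffers and rows. A false buffer has threshold $2$, has two false inputs, and feeds one gate. A false row has threshold $\nu(2B+1)$ and at most $(\nu-1)(2B+1)+2B$ true neighbors. The property holds in both cases.
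\end{proof}

In the next two subsections, $q\ge2$ is the number of gates of this circuit and $o$ is its output gate.

\subsection{Kernels and Maximal Independent Sets}

\begin{lemma}\label{lem:kernel}
Without communication, the players can construct an instance of \kernel, or of \lfmis, on $2q$ vertices whose answer is the value of $z$. In the first case, the vertex order is a topological ordering.
\end{lemma}

\begin{proof}
Go through the gates in topological order and append two vertices $v^+,v^-$ for each gate $v$.
\begin{itemize}
\item If $v$ is an OR gate, append $v^-$ with an arc from $u^+$ for every input $u$. Then append $v^+$ with an arc from $v^-$.
\item If $v$ is an AND gate, append $v^+$ with an arc from $u^-$ for every input $u$. Then append $v^-$ with an arc from $v^+$.
\end{itemize}
By induction, the kernel contains $v^+$ exactly when $v$ is true, and $v^-$ exactly when $v$ is false. We ask about $o^+$. Every arc goes from an earlier vertex to a later one. So the kernel is also the lexicographically-first maximal independent set of the underlying undirected graph. By Lemma~\ref{lem:circuit}, each arc is fixed or known to one player.
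\end{proof}

\subsection{Degeneracy}

\begin{lemma}\label{lem:degen}
Without communication, the players can construct an instance of \degen on $7q+2$ vertices whose answer is yes if and only if the value of $z$ is $0$.
\end{lemma}

\begin{proof}
Let $k:=3q$. Start with the undirected graph of gates and wires. Add two cliques on $k+1$ vertices each. Split clique $i$ into a set $Z_i$ of $q+1$ vertices and a set $P_i$ of $2q$ vertices. In each $Z_i$, delete one edge and join both of its ends to $o$. Every vertex of $Z_i$ now has degree exactly $k$.

Finally, join each gate $v$ to as many vertices of $P_1\cup P_2$ as are needed to make its degree exactly $k-1+\theta(v)$. This is possible because its degree so far is at most $q+3\le k-1$, and the target degree is at most $4q=|P_1\cup P_2|$. For a column, these edges are added by the player who knows its wires. For every other gate, they are fixed.

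Suppose that $o$ is false, and delete all true gates. Every clique vertex keeps at least $k$ neighbors, since $o$ remains. By the third property in Lemma~\ref{lem:circuit}, a false gate $v$ loses at most $\theta(v)-1$ neighbors, so it also keeps at least $k$. The answer is yes.

Suppose that $o$ is true. We delete all vertices one at a time, each having degree less than $k$ when it is deleted. This shows that the answer is no.
\begin{enumerate}
\item Delete the true gates in topological order. Each such gate $v$ has already lost at least $\theta(v)$ neighbors.
\item Delete each $Z_i$, starting with a former neighbor of $o$ and then the other one. Each vertex of $Z_i$ has lost at least one neighbor by its turn.
\item Delete each $P_i$. Its vertices now have degree at most $(2q-1)+q=k-1$.
\item Delete the remaining gates, which now have degree less than $q$.\qedhere
\end{enumerate}
\end{proof}

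\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
Let $n$ be large and put $T:=4p$, so that $K=O(\log n)$. Let $N$ be the largest power of two not exceeding $\gamma n/(TK)$, where $\gamma>0$ is a small constant. Then $\sigma=O(\log^2n)$, and $N=\Omega(\log^5n)$ because $p\le n/\log^6n$. So $b:=\lfloor N/\sigma^2\rfloor$ is at least $20$, and $B=\Theta(N/\sigma)$. The circuit has $q=O(TKN)$ gates, so $7q+2\le n$ if $\gamma$ is small enough. Pad the instances of Lemmas~\ref{lem:kernel} and~\ref{lem:degen} with isolated vertices.

By Fact~\ref{fact:stream}, a $p$-pass algorithm with space $S$ for any of the three problems solves $\chase(T,N,b)$ with fewer than $T/2$ messages. Theorem~\ref{thm:chase} gives $2pS\ge TNB/256$. Hence
\[
S=\Omega(N^2/\sigma)=\Omega\big(n^2/(p^2\log^4n)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sqrt}]
The lower bounds follow by taking $S=\tO(n)$. For the upper bounds, note that the kernel is given by the recurrence $\mathrm{DP}[v]=\bigwedge_{(u,v)\in E}\neg\mathrm{DP}[u]$. The block algorithm of \cite[Theorem 4.1]{GJ26} evaluates it in $O(\sqrt n)$ passes given a topological ordering. Each pass stores the edges inside the next block of $\lceil\sqrt n\rceil$ vertices, and one bit per vertex of the block that summarizes the earlier blocks. For \lfmis, orient each edge towards its larger end, so that the ordering is known. For \kernel, an ordering can first be found in $n^{1/3+o(1)}$ passes \cite{HLMT26}.
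\end{proof}

\section{Consequences for Complexity Classes Based on Semi-Streaming Passes}\label{sec:classes}

Following \cite{GJ26}, call a problem $\Pi'$ \emph{$\Pi$-Hard} if a $p$-pass semi-streaming algorithm for $\Pi'$ yields an $O(p)$-pass one for $\Pi$. Our bounds separate several of the resulting classes unconditionally.

\begin{proposition}
None of reachability, topological sorting, and SCC decomposition is \kernel-Hard, \lfmis-Hard, or \degen-Hard.
\end{proposition}

\begin{proof}
The first three problems have randomized $n^{1/3+o(1)}$-pass semi-streaming algorithms \cite{HLMT26}. The last three need $\tOmega(\sqrt n)$ passes by Corollary~\ref{cor:sqrt}.
\end{proof}

Thus, evaluating a DP along a topological ordering can be polynomially harder than finding the ordering.

\begin{proposition}
None of the following problems is \lfdfs-Hard: \lfdfs on DAGs, undirected DFS with arbitrary tie-breaking, \kernel, and \lfmis.
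\end{proposition}

\begin{proof}
Each has an $n^{1/2+o(1)}$-pass semi-streaming algorithm, by \cite{GJ26}, \cite{CFHT20}, and Corollary~\ref{cor:sqrt}. By Corollary~\ref{cor:dfs}, \lfdfs needs $\tOmega(n)$ passes.
\end{proof}

\section{AI Disclosure Statement}

The results and the text of this paper were produced by Claude, an AI system developed by Anthropic.

\end{document}
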